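\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\XX}{\mathbb X}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\e}{\mathbf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\bPsi}{\mathbf\Psi}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Hyperbolic Volume in Quantum Higher Teichm\"uller Theory]
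{Hyperbolic Volume in Quantum Higher Teichm\"uller Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When $q=e^{2\pi i/N}$, an ideal triangulation of a punctured surface singles out a Hermitian norm on each irreducible representation of the quantum Teichm\"uller space, and of its analogues for $\mathrm{PGL}_m$. We determine the exact exponential rate at which the norms given by two triangulations move apart as $N\to\infty$, over a generic point of the classical moduli space. It is the maximum of a sum of dilogarithms, and the same formula holds for skew-symmetric cluster transformations in general. We deduce a volume conjecture for operator norms, valid for every pseudo-Anosov mapping class and in every rank: the growth rate per iteration is $\binom{m+1}{3}/4\pi$ times the hyperbolic volume of the mapping torus. We also show that these norms recover the Weil--Petersson metric up to quasi-isometry.
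\end{abstract}

\maketitle

Let $S$ be an oriented surface of finite type, with at least one puncture and negative Euler characteristic. The quantum Teichm\"uller space of L.~Chekhov and V.~V.~Fock \cite{CF} and R.~Kashaev \cite{Ka2} is made of one quantum torus for each ideal triangulation of $S$, together with coordinate changes between these tori. Fock and A.~B.~Goncharov \cite{FG1,FG2} extended the construction from $\PGL_2$ to $\PGL_m$. When $q$ is a root of unity, F.~Bonahon and X.~Liu \cite{BL} showed that a classical point determines finitely many irreducible representations, all of finite dimension. J.~Roger \cite{Ro} proved that these representations factorize along the strata of the Weil--Petersson completion of Teichm\"uller space.

A central expectation about these representations is that they detect $3$--dimensional hyperbolic geometry as the order of $q$ grows. This goes back to Kashaev's volume conjecture \cite{Ka1} and to the invariants of S.~Baseilhac and R.~Benedetti \cite{BB}. Bonahon, H.~Wong and T.~Yang \cite{BWY1} conjectured that, for $q=e^{2\pi i/N}$, the trace of the intertwiner of a pseudo-Anosov map $\phi$ grows like $\exp(N\vol(M_\phi)/4\pi)$, where $M_\phi$ is the mapping torus. The two families of invariants are compared in \cite{GY}. Asymptotics have been established for particular bundles whose fiber is a once-punctured torus or a four-punctured sphere \cite{BWY2,Pan,BBA}. The general difficulty is that the invariants are sums in many variables with exponentially large cancellations. I am not aware of an earlier asymptotic result of this kind for $m\geq3$.

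The goal of this paper is to prove a version of the conjecture in which the trace is replaced by the operator norm, for all punctured surfaces, all pseudo-Anosov maps and all ranks.

More precisely, let $N$ be odd and $q=e^{2\pi i/N}$. Let $\s$ be a skew-symmetric integer $d\times d$ matrix with no zero row, and let $\T^q_\s$ be the algebra with generators $X_1^{\pm1},\ldots,X_d^{\pm1}$ and relations $X_iX_j=q^{2\s_{ij}}X_jX_i$. An irreducible representation $\rho$ of $\T^q_\s$ sends each $X_i^N$ to a scalar $r_i$. We call $r=(r_1,\ldots,r_d)\in\TT=(\C^*)^d$ the \emph{shadow} of $\rho$. The space of $\rho$ carries a Hermitian norm $|\cdot|_\rho$, unique up to scale, for which every $\rho(X_i)$ is a multiple of a unitary operator.

Let $\Phi$ be a quantum cluster transformation, that is, a composition of $n$ mutations starting from $\s$. For $x\in\TT$, let $a_j(x)$ be the classical value of the coordinate mutated at step $j$. Let $\TT^\circ$ be the set of $x$ for which, successively, $a_1(x),\ldots,a_n(x)\neq-1$. The \emph{volume function} of $\Phi$ is
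\[
V(x)=\sum_{j=1}^nD\big(-a_j(x)\big),\qquad x\in\TT^\circ,
\]
where $D$ is the Bloch--Wigner dilogarithm.

If the shadow $r$ of $\rho$ lies in $\TT^\circ$, then $\rho\circ\Phi$ is an irreducible representation of the new quantum torus on the same vector space. We scale the two norms so that their unit balls have the same volume, and define the \emph{distortion} of $\Phi$ at $r$ by
\[
\Delta_N(\Phi,r)=\max_\rho\ \sup_{v\neq0}\ \frac{|v|_\rho}{|v|_{\rho\circ\Phi}}.
\]
The maximum is over the finitely many irreducible representations with shadow $r$. In the setting of \cite{BL}, it is a maximum over the weights at the punctures. Equivalently, $\Delta_N(\Phi,r)$ is the largest operator norm of the intertwiners of $\Phi$ over $r$, normalized to have determinant of modulus $1$.

We say that $r$ is \emph{generic} if its coordinates are algebraically independent over $\Q$. Almost every point of $\TT$, and almost every point of $\R_+^d$, is generic.

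\begin{thm}
\label{thm1}
For every cluster transformation $\Phi$ and every $r\in\TT^\circ$,
\[
\limsup_{N\to\infty}\frac{4\pi}N\log\Delta_N(\Phi,r)\leq\sup_{x\in\TT^\circ}V(x).
\]
If $r$ is generic, the limit exists and is equal to $\sup V$.
\end{thm}

For two ideal triangulations $\la$, $\la'$ of $S$, let $\Phi^m_{\la\la'}$ be the coordinate change of the quantum Teichm\"uller space for $\PGL_m$, $m\geq2$. By Theorem~\ref{thm1}, the limit
\[
d_m(\la,\la')=\lim_{N\to\infty}\frac{4\pi}N\log\Delta_N(\Phi^m_{\la\la'},r)
\]
exists for generic $r$ and does not depend on $r$. This applies to almost every point of the enhanced Teichm\"uller space and of its higher analogues.

\begin{thm}
\label{thm2}
For every pseudo-Anosov mapping class $\phi$ of $S$ and every $m\geq2$,
\[
\lim_{k\to\infty}\frac1k\,d_m(\la,\phi^k\la)=\binom{m+1}{3}\vol(M_\phi).
\]
\end{thm}

The inequality in Theorem~\ref{thm1} holds at all shadows. It therefore gives the upper bound in the higher rank form of the conjecture for traces.

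\begin{cor}
\label{cor}
Let $\phi$ be pseudo-Anosov and let $r\in\TT^\circ$ be fixed by $\phi$. For each odd $N$, let $\rho_N$ be an irreducible representation with shadow $r$ whose isomorphism class is fixed by $\phi$. Let $L_N$ be the corresponding intertwiner, with $|\det L_N|=1$. Then
\[
\limsup_{N\to\infty}\frac{4\pi}N\log|\operatorname{Trace}L_N|\leq\binom{m+1}{3}\vol(M_\phi).
\]
\end{cor}

The geometry behind the factorization rules of \cite{Ro} can also be read from these norms.

\begin{thm}
\label{thm3}
Fix $m$, $\la$ and a point $X$ of the Teichm\"uller space of $S$. There is a constant $C$ such that, for every mapping class $\phi$,
\[
C^{-1}d_{WP}(X,\phi X)-C\leq d_m(\la,\phi\la)\leq C\,d_{WP}(X,\phi X)+C.
\]
\end{thm}

The conjecture of \cite{BWY1} itself is not proved here. Our lower bounds concern norms at generic shadows, whereas that conjecture concerns traces at $\phi$--invariant ones.

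To prove Theorem~\ref{thm1}, we place the matrix coefficients of the intertwiner in a family of state sums with one parameter for each mutation. For generic parameters, Morse theory shows that the growth of such a sum is the volume of some solution of a system of gluing equations. The parameters that we need are not generic, and solutions can escape to infinity as one approaches them. The quantum Laurent phenomenon shows that the escaping solutions never dominate, provided that the approach is made from within a certain cone. A count of dimensions and a Galois conjugation then show that the solution of largest volume does contribute.

Several ingredients come from earlier work. The cyclic quantum dilogarithm is due to L.~Faddeev and Kashaev \cite{FK}, and was applied to cluster transformations in \cite{FG2,IY}. Passing between finite sums and integrals of Faddeev's function by residues goes back to \cite{Ka1}; see also \cite{GK}. The idea of describing the contours of such integrals by a filtered homology with deformed coefficients is due to M.~Kontsevich and Y.~Soibelman \cite{KS}; see also \cite{FW}. The geometric input in higher rank is taken from \cite{DGG,BBI}.

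\section{Algebraic background}

Throughout the paper, $\langle\ ,\ \rangle$ is the standard pairing, $x^v$ denotes a monomial, and integer vectors are measured in the $\ell^1$--norm. The letter $C$ denotes constants which do not depend on $N$.

\subsection{Cluster transformations}

We view $\s$ as a bilinear form on $\Z^d$, with basis $e_1,\ldots,e_d$. The Weyl ordered monomials $X_v$, $v\in\Z^d$, satisfy $X_vX_w=q^{\s(v,w)}X_{v+w}$. Let $\Psi$ be a formal solution of $\Psi(X)=(1+qX)\Psi(q^2X)$. Conjugation by $\Psi(X_v)$ is an automorphism $\mu_v$ of the fraction algebra of $\T^q_\s$, given by
\[
\mu_v(X_w)=(1+qX_v)(1+q^3X_v)\cdots(1+q^{2s-1}X_v)\,X_w\quad\text{if }s=\s(w,v)\geq0.
\]
The mutation at $k$ sends the new generator $X_i'$ to $\mu_{e_k}(X_{e_i'})$, where $e_k'=-e_k$ and $e_i'=e_i+\max(\s_{ki},0)e_k$ for $i\neq k$ (see \cite{FG2}). Hence a composition of $n$ mutations has the form
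\[
\Phi(X_i')=\mu_{v_1}\circ\cdots\circ\mu_{v_n}(X_{e_i'})
\]
for a basis $(e_i')$ of $\Z^d$ and primitive vectors $v_1,\ldots,v_n$. Mutations do not create zero rows, so $\s(v_j,\cdot)\neq0$. We fix $\Phi$ until Section~\ref{surfaces}.

Let $\e_1,\ldots,\e_n$ be the basis of $\Z^n$, and set
\[
\bs_j=\sum_{i<j}\s(v_j,v_i)\,\e_i,\qquad \iota g=\sum_j\langle g,v_j\rangle\,\e_j\quad(g\in\R^d).
\]
The functions $a_j$ of the introduction, and $b_j=1+a_j$, are given recursively by
\begin{equation}
\label{classrec}
a_j=x^{v_j}b^{\bs_j},\qquad b_j=1+x^{v_j}b^{\bs_j}.
\end{equation}

\subsection{The Laurent phenomenon}

For $p\in\Z^n$, set
\[
\bPsi(p)=\Psi(q^{-2p_1}X_{v_1})\cdots\Psi(q^{-2p_n}X_{v_n}).
\]
The element $R(p)=\bPsi(p)\bPsi(0)^{-1}$ belongs to the fraction algebra. Applying the functional equation to the $j$--th factor and moving $X_{v_j}$ to the left, we obtain the quantum form of (\ref{classrec}):
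\begin{equation}
\label{rec}
\bPsi(p+\e_j)=\bPsi(p)+q^{-1-2p_j}X_{v_j}\bPsi(p+\bs_j).
\end{equation}

\begin{lem}
\label{cone}
There is a convex cone $\mathcal C\subset\R^n$ with non-empty interior having the following property. For each $p\in\mathcal C\cap\Z^n$, there is a Laurent polynomial $P_p$ such that the relations (\ref{rec}) imply
\[
\bPsi(p+p')=P_p(q,q^{-2p'};X)\,\bPsi(p')\quad\text{for all }p'\in\Z^n.
\]
\end{lem}

\begin{proof}
Let $\mathcal C$ be defined by $p_i\geq\sum_{j>i}K^{j-i}p_j$ for $i=1,\ldots,n$, with $K$ large compared to the $|\s(v_i,v_j)|$. Suppose that $p\in\mathcal C\cap\Z^n$ has last non-zero entry $p_j$. Then (\ref{rec}) expresses $\bPsi(p+p')$ through the terms in which $p$ is replaced by $p-\e_j$ and by $p-\e_j+\bs_j$. Both vectors lie in $\mathcal C$, and are smaller than $p$ in the lexicographic order read from the right. We conclude by induction.
\end{proof}

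The same computation with (\ref{classrec}) shows that $P_p(1,1;x)=b(x)^p$.

Let $g_1,\ldots,g_d$ be the basis of $\Z^d$ defined by $\langle g_i,e_j'\rangle=-\delta_{ij}$.

\begin{thm}[Berenstein--Zelevinsky \cite{BZ}]
\label{laurent}
Each $R_i=R(\iota g_i)$ is a Laurent polynomial in $X_1,\ldots,X_d$ with coefficients in $\Z[q^{\pm1}]$.
\end{thm}

To recognize the usual statement, adjoin variables $Z_g$ with $Z_gX_v=q^{2\langle g,v\rangle}X_vZ_g$. The elements $\mu_{v_1}\circ\cdots\circ\mu_{v_n}(Z_{g_i})=Z_{g_i}R_i$ are then, up to frozen monomials, the quantum cluster variables of the final seed.

\section{Changes of coordinates: geometric aspects}

\subsection{The graph of a cluster transformation}

Let $\Gamma\subset\TT\times\TT$ be the closed subvariety of points $(x,z)$ satisfying
\[
z^{g_i}=R_i(x)|_{q=1},\qquad i=1,\ldots,d.
\]
It projects isomorphically onto a Zariski open subset of the first factor. In particular it is smooth and irreducible of dimension $d$, and these equations generate its ideal $\mathcal I$. We identify $\TT^\circ$ with a dense open subset of $\Gamma$, on which $z^g=b(x)^{\iota g}$.

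Write $(\log x,\log z)=\mathsf R+i\mathsf A$, with $\mathsf R$ and $\mathsf A$ in $\R^{2d}$. Consider the symplectic form
\[
\omega\big((\xi,\eta),(\xi',\eta')\big)=\langle\xi,\eta'\rangle-\langle\xi',\eta\rangle-\s(\eta,\eta').
\]
By (\ref{classrec}), in the exterior square of the group of units of $\TT^\circ$,
\[
\sum_ja_j\wedge b_j=\sum_kx_k\wedge z_k-\sum_{k<l}\s_{kl}\,z_k\wedge z_l.
\]
Since $d\log a_j\wedge d\log b_j=0$, the variety $\Gamma$ is Lagrangian for the complexification of $\omega$. Since $dD(-a_j)=\log|a_j|\,d\arg b_j-\log|b_j|\,d\arg a_j$, we also get
\[
dV=\omega(\mathsf R,d\mathsf A).
\]
The right hand side is a smooth $1$--form on $\Gamma$ which is exact off a divisor. Hence $V$ extends to a smooth bounded function on $\Gamma$.

\begin{lem}
\label{max}
The function $V$ attains its supremum on $\Gamma$ at a point where $\mathsf R=0$.
\end{lem}

\begin{proof}
The function $|\mathsf R|^2$, taken in the Euclidean norm, is proper on $\Gamma$. So $V-\eps|\mathsf R|^2$ has a maximum for every $\eps>0$. It suffices to show that $\mathsf R=0$ at this maximum when $\eps$ is small.

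Define $J$ by $\omega(J\cdot,\cdot)=\langle\cdot,\cdot\rangle$. The differential of $V-\eps|\mathsf R|^2$ is the imaginary part of the complex linear form $\omega(\mathsf R-2i\eps J\mathsf R,\cdot)$. Since $\Gamma$ is Lagrangian, the vector $\mathsf R-2i\eps J\mathsf R$ is tangent to $\Gamma$ at the maximum.

On a holomorphic disc in $\Gamma$ with tangent vector $\mathsf p+i\mathsf p'$, the Laplacian of $V$ is $2\omega(\mathsf p,\mathsf p')$, and that of $|\mathsf R|^2$ is $2|\mathsf p|^2+2|\mathsf p'|^2$. For the tangent vector above, the Laplacian of $V-\eps|\mathsf R|^2$ is therefore
\[
4\eps|\mathsf R|^2-2\eps|\mathsf R|^2-8\eps^3|J\mathsf R|^2.
\]
For small $\eps$ this is positive unless $\mathsf R=0$.
\end{proof}

\subsection{A finite projection}

Let $M$ be an integer bilinear form on $\Z^d$ with $M(v,w)-M(w,v)=\s(v,w)$. Define the vector $Mw$ by $\langle Mw,v\rangle=M(w,v)$, and the map $\Pi\colon\Gamma\to\TT$ by
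\[
\Pi(x,z)^w=x^wz^{Mw}.
\]

\begin{lem}
\label{finite}
The form $M$ can be chosen so that $\Pi$ is a finite morphism.
\end{lem}

\begin{proof}
By Bergman's theorem \cite{Be}, the limiting directions of $\mathsf R(\Gamma)$ lie in a finite union of $d$--dimensional subspaces of $\R^{2d}$. The map $\Pi$ is proper, hence finite, as soon as these subspaces are transverse to the kernel of the linear map $\mathsf R\mapsto\log|\Pi|$.

The form $M$ may be changed by any symmetric integer form. As it varies, these kernels form a Zariski dense set of Lagrangian subspaces. So it is enough to see that every $d$--dimensional subspace $W$ has a Lagrangian complement. Let $W_0=W\cap W^\perp$, and write $W=W_0\oplus W_1$ and $W^\perp=W_0\oplus W_2$. Then $W_1$ and $W_2$ are symplectic of the same dimension. Take the graph of an anti-symplectic isomorphism $W_1\to W_2$, together with a Lagrangian complement of $W_0$ in $(W_1\oplus W_2)^\perp$.
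\end{proof}

We fix such an $M$. The map $\Pi$ is then surjective and open.

\subsection{The gluing equations}
\label{gluing}

Let $Q$ be the symmetric $n\times n$ matrix with $Q_{ij}=M(v_i,v_j)$ for $i\leq j$. It satisfies $Q\e_j=\iota Mv_j-\bs_j$. Define $G\colon(\C\smallsetminus\{0,1\})^n\to(\C^*)^n$ by
\[
G_j(b)=(b_j-1)\,b^{Q\e_j}.
\]
Suppose that $G_j(b)=t_ju^{v_j}$ for all $j$, where $u\in\TT$ and $t\in(\C^*)^n$. Define $z$ and $x$ by $z^g=b^{\iota g}$ and $x^w=u^wz^{-Mw}$. The equations then read
\begin{equation}
\label{deformed}
b_j=1+t_j\,x^{v_j}b^{\bs_j}.
\end{equation}
Thus a solution $b$ is determined by $z$, and satisfies $b^p=P_p(1,t;x)$ for $p\in\mathcal C\cap\Z^n$. For $t=1$ this identifies the fiber of $G$ over $(u^{v_j})_j$, as a scheme, with $\Pi^{-1}(u)\cap\TT^\circ$.

Let $\Omega\subset(\C^*)^n$ be a dense Zariski open set over which $G$ is a finite unramified covering. We fix an integer vector $p^0$ in the interior of $\mathcal C$ such that the curve $t\mapsto(t^{p^0_j})_j$ meets $\Omega$. The function $b^{p^0}$ is regular and non-zero on $\Gamma$. Its norm under $\Pi$ is a non-zero Laurent polynomial $\Theta(u)$, whose pullback to $\Gamma$ is divisible by $b^{p^0}$.

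We say that $\vartheta\in\R^d$ is \emph{regular} if $u=e^{-i\vartheta}$ satisfies the following conditions:
\begin{enumerate}
\item $\Theta(u)\neq0$;
\item $\Pi^{-1}(u)$ consists of $\deg\Pi$ distinct points, all in $\TT^\circ$;
\item $(t^{p^0_j}u^{v_j})_j\in\Omega$ for all but finitely many $t\in\C^*$.
\end{enumerate}
These conditions hold on a dense Zariski open subset of $\TT$, so regular vectors are dense in $\R^d$.

\section{Changes of coordinates: quantum aspects}

From now on $N$ is odd and $q=e^{2\pi i/N}$.

\subsection{The intertwiner}

Let $\A_N$ be the finite dimensional $C^*$--algebra with a basis of unitaries $U_v$, $v\in(\Z/N)^d$, satisfying $U_vU_w=q^{\s(v,w)}U_{v+w}$.

Fix $r\in\TT^\circ$. Choose logarithms of the $b_j(r)$ and of the coordinates of $\Pi(r)$, independently of $N$. Set
\[
\beta=\exp\big(\tfrac1N\log b(r)\big),\quad\upsilon=\exp\big(\tfrac1N\log\Pi(r)\big),\quad y^w=\upsilon^w\beta^{-\iota Mw},\quad\alpha_j=y^{v_j}\beta^{\bs_j}.
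\]
All these numbers are $1+O(1/N)$. They satisfy $y^N=r$, $\alpha_j^N=a_j(r)$ and $\alpha_j\beta^{Q\e_j}=\upsilon^{v_j}$. We map $\T^q_\s$ onto $\A_N$ by $X_v\mapsto y^vU_v$. This identifies the irreducible representations with shadow $r$, and their norms, with the irreducible $*$--representations of $\A_N$.

Since $\beta_j^N=1+\alpha_j^N$, there is a function $\psi_j$ on the $N$--th roots of unity such that
\[
\beta_j\psi_j(t)=(1+q\alpha_jt)\,\psi_j(q^2t),\qquad\prod_t|\psi_j(t)|=1.
\]
We have $|1+q\alpha_jt|\geq1/CN$, because $a_j(r)\neq-1$. Comparing Riemann sums with integrals gives
\begin{equation}
\label{riemann}
\log|\psi_j(t)|=\tfrac N{4\pi}D(-t)+o(N),
\end{equation}
uniformly in $t$. For $p\in\Z^n$, we define the invertible elements
\[
\Lambda(p)=\beta^p\,\psi_1(q^{-2p_1}U_{v_1})\cdots\psi_n(q^{-2p_n}U_{v_n})\in\A_N,\qquad\Lambda=\Lambda(0).
\]

\begin{lem}
\label{intertwiner}
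We have $\|\Lambda\|\geq1$ and $\Delta_N(\Phi,r)=e^{o(N)}\|\Lambda\|$. In addition,
\begin{align}
\Lambda(p+p')&=P_p(q,q^{-2p'};X)\,\Lambda(p')&&(p\in\mathcal C\cap\Z^n,\ p'\in\Z^n),\label{rel1}\\
\Lambda(\iota g_i)&=R_i\,\Lambda&&(i=1,\ldots,d).\label{rel2}
\end{align}
\end{lem}

\begin{proof}
By the functional equation of the $\psi_j$, the image of $\Phi(X_i')$ in $\A_N$ is a scalar multiple of $\Lambda U_{e_i'}\Lambda^{-1}$. Hence $|v|_{\rho\circ\Phi}$ is proportional to $|\rho(\Lambda)^{-1}v|_\rho$, and
\[
\Delta_N(\Phi,r)=\max_\rho\|\rho(\Lambda)\|\,|\det\rho(\Lambda)|^{-1/\dim\rho}.
\]
Since $\s(v_j,\cdot)\neq0$, the spectrum of $\rho(U_{v_j})$, with multiplicities, is invariant under a subgroup of bounded index in the $N$--th roots of unity. The mean of $D$ on the unit circle is $0$, so the determinant factor is $e^{o(N)}$ by (\ref{riemann}). In the regular representation $|\det\Lambda|=1$, so $\|\Lambda\|\geq1$.

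The elements $\Lambda(p)$ satisfy (\ref{rec}), which gives (\ref{rel1}). For (\ref{rel2}), choose an integer vector $p$ such that $p$ and $p+\iota g_i$ lie in $\mathcal C$, and let $P=P_p(q,q^{-2\iota g_i};X)$. Lemma~\ref{cone} and Theorem~\ref{laurent} give the identity of Laurent polynomials $PR_i=P_{p+\iota g_i}(q,1;X)$. Hence
\[
P\,\Lambda(\iota g_i)=\Lambda(p+\iota g_i)=PR_i\,\Lambda.
\]
The first equality shows that $P$ is invertible in $\A_N$, so it can be cancelled.
\end{proof}

\subsection{State sums}

Let $\ell$ be the linear form on $\A_N$ with $\ell(U_w)=q^{M(w,w)}$. The \emph{state sum} of $r$ is the function $F(p)=\ell(\Lambda(p))$ on $\Z^n$. Writing $\psi_j(t)=\sum_kc_j(k)t^k$, we have
\begin{equation}
\label{statesum}
F(p)=\sum_{k\in(\Z/N)^n}q^{\langle Qk,k\rangle}\prod_jc_j(k_j)\,(\beta_jq^{-2k_j})^{p_j},\qquad\frac{c_j(k)}{c_j(k-1)}=\frac{q^{-1}\alpha_j}{\beta_jq^{-2k}-1}.
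\end{equation}
For $s\geq0$ and $g\in\Z^d$, we write $F_s(g)=F(\iota g+sp^0)$.

Let $Z^g$ be the operator on $\A_N$ defined by $Z^gU_w=\beta^{\iota g}q^{-2\langle g,w\rangle}U_w$. Then $Z^g\Lambda(p)=\Lambda(p+\iota g)$. For $Y\in\A_N$, set $\check Y(g)=\ell(Z^gY)$. Up to the factor $\beta^{\iota g}$, this is the finite Fourier transform of the coefficients of $Y$, each multiplied by a phase. Since $F_0=\check\Lambda$, we obtain
\begin{equation}
\label{norm}
\max_{g\in[0,N)^d}|F_0(g)|=N^{O(1)}\|\Lambda\|,\qquad F_0(g+Ng')=z(r)^{g'}F_0(g).
\end{equation}
From $\ell(U_wU_v)=q^{M(w,w)+2M(w,v)}\ell(U_v)$ we get
\begin{equation}
\label{operators}
\begin{aligned}
(Z^{g'}Y)\check{\ }(g)&=\check Y(g+g'),\\
(X_wY)\check{\ }(g)&=q^{M(w,w)}\,\upsilon^wq^{-2\langle g,w\rangle}\,\check Y(g-Mw).
\end{aligned}
\end{equation}
So (\ref{rel1}) and (\ref{rel2}) are difference equations for $F$, whose coefficients depend on $r$ only through $\upsilon$.

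We call \emph{admissible} any linear combination of the state sums of points of $\Pi^{-1}(\Pi(r))\cap\TT^\circ$, all formed with the same $\log\Pi(r)$. Admissible functions satisfy the same difference equations.

\subsection{Slow variation}

By Lemma~\ref{finite}, there is a finite set $\mathcal S\subset\Z^d$ containing $0$ such that the monomials $z^g$, $g\in\mathcal S$, generate $\C[\Gamma]$ as a module over $\C[u^{\pm1}]$, where $u=\Pi(x,z)$. We set
\[
[F]_s(g)=\max_{g'\in\mathcal S}|F_s(g+g')|.
\]

\begin{prop}
\label{slow}
Let $\vartheta$ be regular, and let $g_N=\frac N{4\pi}\vartheta+O(1)$ be integer vectors. There are constants $K>1$ and $\eps_0>0$, depending only on $\vartheta$, such that for $N$ large every admissible $F$ satisfies:
\begin{enumerate}
\item $[F]_0(g')\leq K^{|g'-g|}\,[F]_0(g)$ for all $g,g'\in\Z^d$;
\item $[F]_{s'}(g')\leq K^{|s'-s|+|g'-g|}\,[F]_s(g)$ whenever $s$, $s'$, $|g-g_N|$ and $|g'-g_N|$ lie in $[0,\eps_0N]$.
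\end{enumerate}
\end{prop}

\begin{proof}
To a Laurent polynomial $B=\sum B_{w,g}x^wz^g$ we associate the difference operator $\widehat B=\sum B_{w,g}X_wZ^g$, acting by (\ref{operators}). Up to operators of bounded order with coefficients $O(1/N)$, this assignment is multiplicative and sends $u^w$ to multiplication by $q^{-2\langle g,w\rangle}$. Below, $\eta$ denotes quantities of the form $Cs/N+O(1/N)$, with $C$ independent of $r$.

We claim that for $B\in\mathcal I$ there are integers $k,k'\geq1$ such that
\begin{equation}
\label{claim}
|\widehat BF_s(g)|\leq\eta\max_{|g''-g|\leq k'}|F_{s_-}(g'')|,\qquad s_-=\max(s-k,0).
\end{equation}
Take any $k$ so large that $kp^0+\iota g\in\mathcal C$ for all the exponents $g$ occurring in $B$. If $s\geq k$, then (\ref{rel1}) gives
\[
\widehat BF_s=\sum B_{w,g}\,X_w\,P_{kp^0+\iota g}\big(q,q^{-2(s-k)p^0};X\big)\,F_{s-k}.
\]
When $q$ and $q^{-2(s-k)p^0}$ are replaced by $1$, the polynomial on the right becomes $b(x)^{kp^0}B|_\Gamma=0$. So its coefficients are bounded by $\eta$.

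If $s<k$, then $F_s=P_{sp^0}(q,1;X)F_0$. The polynomial $B\,P_{sp^0}(1,1;x)$ lies in the ideal generated by the $z^{g_i}-R_i(x)$, and the operators $Z^{g_i}-R_i$ kill $F_0$ by (\ref{rel2}). This proves the claim.

We apply (\ref{claim}) to finitely many elements of $\mathcal I$, with common $k$ and $k'$. The relations which express $z_i^{\pm1}z^g$, for $g\in\mathcal S$, in terms of the generators give
\begin{equation}
\label{ineq1}
[F]_s(g')\leq C\,[F]_s(g)+\eta\max_{|g''-g|\leq k'}[F]_{s_-}(g'')\quad\text{if }|g'-g|=1.
\end{equation}
By (\ref{rel1}) with $p=p^0$,
\begin{equation}
\label{ineq2}
[F]_{s+1}(g)\leq C\max_{|g''-g|\leq k'}[F]_s(g'').
\end{equation}
Finally, for $g\in\mathcal S$, the function $\Theta(u)z^g$ is equal on $\Gamma$ to $b^{p^0}$ times a $\C[u^{\pm1}]$--combination of the generators. Together with (\ref{rel1}), this gives
\begin{equation}
\label{ineq3}
|\Theta(q^{-2g})|\,[F]_s(g)\leq C\,[F]_{s+1}(g)+\eta\max_{|g''-g|\leq k'}\big([F]_s(g'')+[F]_{s_-}(g'')\big).
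\end{equation}

To prove (1), fix $g$ and $K_1>2C$. By the quasi-periodicity in (\ref{norm}), for $N$ large the function $g'\mapsto K_1^{-|g'-g|}[F]_0(g')$ attains its maximum at some $g^*$. Then $[F]_0(g'')\leq K_1^{|g''-g^*|}[F]_0(g^*)$ for all $g''$. If $g^*\neq g$, it has a neighbor $g^-$ closer to $g$, and $[F]_0(g^-)\leq[F]_0(g^*)/K_1$. Now (\ref{ineq1}) at $g^-$ gives
\[
[F]_0(g^*)\leq\big(C/K_1+O(1/N)\big)[F]_0(g^*),
\]
so $F_0=0$. In either case (1) holds.

For (2), we take $\eps_0$ so small that $|\Theta(q^{-2g})|$ is bounded below for $|g-g_N|\leq(2k'+2)\eps_0N$, and we take $K_1$ large compared to $C/|\Theta|$ on this set. We show by induction on $s\leq\eps_0N$ that
\[
[F]_s(g')\leq K_1[F]_s(g)\ \text{ for }|g'-g|=1,\qquad[F]_s(g)\leq K_1[F]_{s+1}(g),
\]
for $g$ in a ball around $g_N$ whose radius decreases by $2k'$ at each step. By the induction hypothesis, or by (1) if $s=0$, the error term in (\ref{ineq1}) is at most $\eta K_1^{k+k'}[F]_s(g)$. This gives the first inequality if $\eps_0$ is small. The error term in (\ref{ineq3}) is then at most $2\eta K_1^{k+k'}[F]_s(g)$. It can be absorbed in the left hand side, which gives the second inequality. Together with (\ref{ineq2}), these imply (2) with $K=CK_1^{k'}$.
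\end{proof}

\section{Application of Morse theory to the state sums}

In this section we set $\nu=N/2$, and $N$ tends to infinity in a fixed residue class modulo $4$.

\subsection{Faddeev's function}

We use the function $\Phi^\hbar$ of \cite{Fa}, in the notation of \cite{FG2}, with $\hbar=1/\nu$. Set $E(\xi)=\Phi^\hbar(\xi-\pi i-\pi i\hbar)$. This function is meromorphic and satisfies
\[
E(\xi+2\pi i/\nu)=(1-e^\xi)E(\xi),\qquad E(\xi+2\pi i)=(1-e^{\nu\xi})E(\xi).
\]
Its poles lie on the half-line $i(-\infty,0]$, and its zeros lie on the half-line $i[2\pi,\infty)$. Locally uniformly off these half-lines,
\begin{equation}
\label{faddeev}
E(\xi)=(1-e^\xi)^{-1/2}\exp\Big(-\frac\nu{2\pi i}\Li(e^\xi)\Big)\big(1+o(1)\big),
\end{equation}
where the principal branches on the strip $0<\im\xi<2\pi$ are continued analytically. See \cite{AK} for this formula in the strip. It extends to the rest of the domain by the first functional equation and the Euler--Maclaurin formula.

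For $p\in\Z^n$ and $\xi\in\C^n$, define
\[
I_p(\xi)=\prod_jE(\xi_j)\cdot\exp\Big(\frac\nu{4\pi i}\langle Q\xi,\xi\rangle+\sum_j\big(p_j+\delta_j+\tfrac\nu2\big)\xi_j\Big),
\]
where $\delta_j=\frac12-\frac1{4\pi i}\langle\log\Pi(r),v_j\rangle$. For $k\in\Z^n$, let $\xi(k)=(\log b(r)-4\pi ik)/N$.

\begin{lem}
\label{interpolation}
There are constants $\kappa_N$, with $|\kappa_N|=e^{o(N)}$, such that for all $p$
\[
F(p)=\kappa_N\sum_{k\in(\Z/N)^n}I_p(\xi(k)).
\]
\end{lem}

\begin{proof}
Put $b=e^{\xi(k)}=\beta q^{-2k}$. When $k$ is replaced by $k-\e_j$, both $I_p(\xi(k))$ and the summand of (\ref{statesum}) are multiplied by
\[
q^{1+Q_{jj}+2p_j}\,\upsilon^{-v_j}\,G_j(b).
\]
So the two are proportional, with a factor independent of $p$. In particular $I_p(\xi(k))$ is $N$--periodic in $k$.

Let $v_{\mathrm{tet}}=\max D=D(e^{i\pi/3})$. By (\ref{riemann}) and Parseval's formula, $\max_k|c_j(k)|=\exp(Nv_{\mathrm{tet}}/4\pi+o(N))$. The same Riemann sums, started near $\xi=\pi i$ where (\ref{faddeev}) applies, give the same estimate for the maximum of $|E(\xi_j(k))|$ over a period. The remaining factors are bounded above and below over a period, because $\re\xi(k)=O(1/N)$.
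\end{proof}

\subsection{A filtered sheaf of contours}

We consider integrands $I_p(\xi)f(e^{\nu\xi})$, where $f(t_1,\ldots,t_n)$ is a rational function which does not depend on $N$.

For $l\in\Z$, define the rational function $d_l$ by $E(\xi-2\pi il)=E(\xi)\,d_l(e^{\nu\xi})$. Since $e^{2\pi i\nu}=-1$, we have $d_l=(1\pm t)\,d_{l+1}$. Let $\mathcal K$ be the constant sheaf on $\C$ with stalk $\C(t)$. Let $\LL_1$ be the subsheaf whose stalk at $\xi$ is
\[
\C(t)\ \text{ if }\re\xi\neq0,\qquad d_l\,\C[t^{\pm1}]\ \text{ if }\xi\in2\pi i(l,l+1].
\]
Let $\LL$ be the exterior tensor product of $n$ copies of $\LL_1$. If $f$ is a section of $\LL$ near a compact set, then $I_p(\xi)f(e^{\nu\xi})$ is holomorphic near this set for $N$ large.

Replacing $\xi$ by $\xi+2\pi i\e_j$ in such an integrand amounts to replacing $f$ by
\begin{equation}
\label{deck}
\chi_j\,(1-t_j)\,t^{Q\e_j}f(t_1,\ldots,-t_j,\ldots,t_n),\qquad\chi_j=i^{N(Q_{jj}+1)}e^{2\pi i\delta_j}.
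\end{equation}
This rule does not depend on $p$ or $N$, and it preserves $\LL$. We use it to regard $\LL$ as a sheaf on $\XX=\C^n/2\pi i\Z^n$, which we identify with $(\C^*)^n$ by $b=e^\xi$.

A class $\mathfrak a\in H^n_c(\XX,\LL)$ is represented by a closed element $\sum\varpi_i\otimes f_i$, where $\varpi_i$ is a compactly supported smooth $n$--form and $f_i$ is a section near its support. For $N$ large we set
\[
\int_{\mathfrak a}I_p=\sum_i\int I_p(\xi)\,f_i(e^{\nu\xi})\,d\xi_1\wedge\cdots\wedge d\xi_n\wedge\varpi_i.
\]
By Stokes' theorem, two representatives give the same value for $N$ large.

\begin{lem}
\label{class}
There is a class $\mathfrak a(r)\in H_c^n(\XX,\LL)$ such that, for $N$ large and all $p$,
\[
\int_{\mathfrak a(r)}I_p=\pm\Big(\frac{2\pi i}\nu\Big)^n\sum_{k\in(\Z/N)^n}I_p(\xi(k)).
\]
It depends only on the numbers $\chi_j$ and $\tau_j=\exp(\frac12\log b_j(r))$, and its construction commutes with field automorphisms of $\C$.
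\end{lem}

\begin{proof}
The exterior tensor product of $n$ copies of the complex $\mathcal K\to\mathcal K/\LL_1$ is a resolution of $\LL$ of length $n$, compatible with (\ref{deck}). Its last term is supported on the compact torus $\re\xi=0$ of $\XX$. So a global section of the last term defines a class in $H^n_c(\XX,\LL)$.

Since $\tau_j\neq\pm1$, the polar part of $\prod_jt_j/(t_j-\tau_j)$ at the point $\tau$ defines a section of the last term over $\C^n$. The corresponding poles of the integrand are the points $\xi(k)$, and the residues are $\nu^{-n}I_p(\xi(k))$. These residues are $N$--periodic in $k$, so the section is invariant under $4\pi i\Z^n$. The sum of its $2^n$ translates by $2\pi i\Z^n/4\pi i\Z^n$ is a section over $\XX$, and we let $\mathfrak a(r)$ be its class.

Passing from this section to a representative of $\mathfrak a(r)$ involves finitely many rational functions on compact sets. For $N$ large, the formula therefore follows from the residue theorem, applied in one variable at a time.
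\end{proof}

Fix $\theta\in\R^n$ and integer vectors $p_N=\frac N{4\pi}\theta+O(1)$. Off the half-lines, $I_{p_N}$ is $\exp(\nu\mathsf S/2\pi i)$ times a bounded factor, where
\[
\mathsf S(\xi)=-\sum_j\Li(e^{\xi_j})+\tfrac12\langle Q\xi,\xi\rangle+i\sum_j(\theta_j+\pi)\xi_j.
\]
The function $\im\mathsf S$ extends continuously to $\C^n$. For a Laurent polynomial $f$, let $\deg_\xi f$ be the maximum of $\langle k,\re\xi\rangle$ over the monomials $t^k$ of $f$. For a quotient, take the difference of the degrees. The \emph{height} of a section $f$ of $\LL$ is the continuous function
\[
h_f(\xi)=\im\mathsf S(\xi)+2\pi\deg_\xi f.
\]
It is compatible with (\ref{deck}), and
\begin{equation}
\label{vertical}
\frac{\partial h_f}{\partial\im\xi_j}=\log|G_j(b)|
\end{equation}
for every $f\neq0$. Locally uniformly on the domain of $f$,
\begin{equation}
\label{height}
|I_{p_N}(\xi)f(e^{\nu\xi})|\leq\exp\big(\tfrac N{4\pi}(h_f(\xi)+o(1))\big).
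\end{equation}
Away from the hypersurfaces $b_j=1$ this follows from (\ref{faddeev}), applied to the functions $E(\xi_j-2\pi il)$. Near them it follows from the maximum principle on small polydiscs.

Let $\LL^{<c}\subset\LL$ be the subsheaf of sections of height less than $c$. The \emph{level} of a class $\mathfrak a$ is the infimum of the numbers $c$ such that $\mathfrak a$ comes from $H_c^n(\XX,\LL^{<c})$.

Near a point where all $b_j\neq1$, the filtration has a simple form. After factoring out the appropriate $d_l(t_j)$, every section expands as a Laurent series in $t$, with finitely many terms above any given height. The height $h_k$ of the monomial $t^k$ is the imaginary part of a holomorphic function $\mathsf S_k=\mathsf S_0+2\pi i\langle k,\xi\rangle$, where $\mathsf S_0$ is a local branch of $\mathsf S$. Hence, locally,
\begin{equation}
\label{split}
\LL^{<c}/\LL^{<c'}=\bigoplus_{k\in\Z^n}\C_{\{h_k<c\}}/\C_{\{h_k<c'\}}.
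\end{equation}

We have $\exp(\partial\mathsf S_k/\partial\xi_j)=e^{i\theta_j}G_j(b)$. So each solution $\g$ of $G(\g)=e^{-i\theta}$ is a critical point of exactly one $h_k$, and there are no other critical points. Subtracting $\sum_j\re\xi_j\,\im(\partial\mathsf S_k/\partial\xi_j)=0$ from $h_k$, we find that the critical value is
\[
V(\g):=-\sum_jD(\g_j)=\sum_jD(1-\g_j).
\]
For $\g=b(x)$, this is the volume function $V(x)$.

\subsection{Asymptotics for generic parameters}

\begin{prop}
\label{morse}
Suppose that $e^{-i\theta}\in\Omega$, and let $\mathfrak a\in H_c^n(\XX,\LL)$ have level $c$. If $c=-\infty$, then $\int_{\mathfrak a}I_{p_N}=O(e^{-CN})$ for every $C$. Otherwise there are constants $A_\g$, not all zero, indexed by the solutions of $G(\g)=e^{-i\theta}$ with $V(\g)=c$, such that for every fixed $p\in\Z^n$
\[
\int_{\mathfrak a}I_{p_N+p}=N^{-n/2}e^{Nc/4\pi}\Big(\sum_\g A_\g\,w_{\g,N}\,\g^p+o(1)\Big).
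\]
The numbers $w_{\g,N}$ do not depend on $\mathfrak a$ or $p$, and are bounded away from $0$ and $\infty$.
\end{prop}

\begin{proof}
The first statement follows from (\ref{height}). For the second one, we lower the class by small steps while controlling its support. We give $\XX$ its flat metric, and write $O^{+t}$ for the $t$--neighborhood of a set $O$.

Let $B$ be a union of small disjoint balls around the solutions $\g$. The map $G$ is a finite covering over a neighborhood of $e^{-i\theta}$. So the critical points are non-degenerate, and there is $\eps\in(0,1)$ such that $|\nabla h_k|\geq2\eps$ outside $B$, for all the local functions $h_k$. The same bound holds in $B$ for those $h_k$ which have no critical point. For $c'\in\R$ and $\eta>0$, set $\W=\LL^{<c'}/\LL^{<c'-\eta}$.

\smallskip\noindent\emph{Step 1.} Every point outside $B$ has a neighborhood $O_0$ such that, for $\eta$ small, for all $c'$ and all open $O\subset O_0$, the map
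\[
H_c^*(O,\W)\longrightarrow H_c^*(O^{+\eta/\eps},\W)
\]
is zero.

We use the following remark. Let $\mathcal F'\subset\mathcal F$ be subsheaves of a constant sheaf. Suppose that their stalks increase in the direction of a vector $\mathsf v$, and that $\mathcal F_\xi\subset\mathcal F'_{\xi+\mathsf v}$ for all $\xi$. Then the homotopy formula for the translations by $s\mathsf v$, $0\leq s\leq1$, shows that every class in $H_c^*(O,\mathcal F/\mathcal F')$ vanishes in $O^{+|\mathsf v|}$.

Suppose first that $b_j=1$ at the given point, for some $j$. We apply the remark to $\LL^{<c'-\eta}\subset\LL^{<c'}$, with $\mathsf v=i\eta\e_j$. The stalks of $\LL$ increase with $\im\xi_j$ by definition. By (\ref{vertical}), all heights decrease at rate at least $1$ in this direction near the point.

If all $b_j\neq1$, we apply the remark to each summand of (\ref{split}). We take $\mathsf v$ of length $\eta/\eps$, opposite to the gradient of $h_k$ at the given point. The functions $h_k$ differ by linear functions, so a single neighborhood works for all $k$.

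\smallskip\noindent\emph{Step 2.} Let $C_0=2(2n+1)/\eps$ and let $Z\subset\XX$ be compact. For $\eta$ small, for all $c'$ and all open $O\subset Z$, every class in $H_c^n(O,\W)$ becomes, in $(O\cup B)^{+C_0\eta}$, the image of a class in $H^n_c(B^{+C_0\eta},\W)$.

Since $\XX$ has dimension $2n$, we can cover $Z\smallsetminus B$ by open sets $O_1,\ldots,O_{2n+1}$ of the following kind. Each is a finite union of open sets with disjoint closures, and each of these closures lies in a neighborhood given by Step 1. For $\eta$ small, the conclusion of Step 1 then holds for all open subsets of $O_i^{+C_0\eta}$.

Write $O=O'\cup O''$, where $O'=O\cap O_1$ and $O''$ is the intersection of $O$ with $B\cup O_2\cup\cdots\cup O_{2n+1}$. The Mayer--Vietoris boundary of our class is supported in $O'\cap O''\subset O_1$, so it vanishes after an enlargement by $\eta/\eps$. The class is then a sum of classes supported in the enlargements of $O'$ and $O''$. The first of these vanishes after a second enlargement. We repeat the argument with $O_2,\ldots,O_{2n+1}$.

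\smallskip\noindent\emph{Step 3.} On a ball, Poincar\'e duality identifies $H_c^n$ of a summand of (\ref{split}) with the relative homology $H_n(\{h_k<c'\},\{h_k<c'-\eta\})$. We apply ordinary Morse theory in balls $B'$ slightly larger than those of $B$. Suppose that $\eta$ is small and that $c'$ and $c'-\eta$ are not critical values. Then the class of Step 2 becomes a combination $\sum A_\g[\g]$ of the descending discs of the critical points with $c'-\eta<V(\g)<c'$.

The class $\mathfrak a$ comes from $H_c^n(O,\LL^{<c_0})$ for some $c_0$ and some relatively compact $O$. Fix $c_1<c$. Let $Z$ be the closed neighborhood of $O\cup B'$ of radius $C_0(c_0-c_1)+1$. Since $C_0$ does not depend on $Z$, we may now choose $\eta$ as small as this $Z$ requires. We also arrange that each interval $[c_0-(l+1)\eta,c_0-l\eta]$ contains at most one critical value, in its interior.

We apply the preceding steps with $c'=c_0,\ c_0-\eta,\ldots$ If all the $A_\g$ vanish at some stage, the long exact sequence shows that $\mathfrak a$ comes from $\LL^{<c'-\eta}$ on the enlarged set, and we continue. The supports stay in $Z$ as long as $c'\geq c_1$. Since $\mathfrak a$ has level $c>c_1$, we reach a stage where some $A_\g\neq0$. Let $c^*$ be the critical value at this stage.

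The class $\mathfrak a$ is then represented by $\sum A_\g$ times forms dual to the descending discs, plus terms of height less than $c'-\eta<c^*$. These terms are negligible by (\ref{height}). The saddle point method and (\ref{faddeev}) give the stated formula with $c^*$ in place of $c$. The representative shows that $c\leq c^*$. The characters $p\mapsto\g^p$ are linearly independent, so the formula and (\ref{height}) show that $c\geq c^*$.
\end{proof}

\subsection{The dominant critical points}

Let $\vartheta$ be regular and $u=e^{-i\vartheta}$. For small $\eps>0$, we apply Proposition~\ref{morse} with
\[
\theta=\iota\vartheta+\eps p^0,\qquad p_N=\iota g_N+s_Np^0,\qquad s_N=\lfloor\eps N/4\pi\rfloor,
\]
where $g_N$ is as in Proposition~\ref{slow}. This is allowed by condition (3) of Section~\ref{gluing}.

By condition (2), each of the $\deg\Pi$ points $b(x)$, $x\in\Pi^{-1}(u)$, deforms to a unique nearby solution of $G=e^{-i\theta}$. We call these solutions \emph{principal}. All other solutions leave every compact subset of $(\C\smallsetminus\{0,1\})^n$ as $\eps\to0$.

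\begin{prop}
\label{principal}
Let $r_1,\ldots,r_l$ be the points of $\Pi^{-1}(\Pi(r))\cap\TT^\circ$, and form the classes $\mathfrak a(r_i)$ with the same $\log\Pi(r)$. Let $\mathfrak a$ be a linear combination of these classes, with coefficients not all zero. If $\eps$ is small enough, depending only on $\vartheta$, then $\mathfrak a$ has finite level and $A_\g=0$ for every solution $\g$ which is not principal.
\end{prop}

\begin{proof}
By Lemmas~\ref{interpolation} and \ref{class}, the function $F(p)=\int_{\mathfrak a}I_p$ is admissible.

The points $z(r_i)$ are distinct. By the quasi-periodicity in (\ref{norm}), each state sum which occurs in $F_0$ can therefore be recovered from boundedly many translates of $F_0$ by $N\Z^d$. Since $\|\Lambda\|\geq1$, it follows that $|F_0(g)|\geq e^{-o(N)}$ for some $g$ with $|g|\leq CN$. By Proposition~\ref{slow}, $[F]_{s_N}(g_N)\geq e^{-CN}$. So the level $c$ of $\mathfrak a$ is finite.

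Along a subsequence, the numbers $w_{\g,N}$ have non-zero limits $w_\g$. The functions $N^{n/2}e^{-Nc/4\pi}F_{s_N+s}(g_N+g)$ then converge pointwise to
\[
f(g,s)=\sum_\g A_\g w_\g\,\g^{\iota g+sp^0},\qquad(g,s)\in\Z^d\times\Z.
\]
By Proposition~\ref{slow}, $|f(g,s)|\leq CK^{|g|+|s|}$. The characters in this sum are distinct, because a solution is determined by $z$. So each character with $A_\g\neq0$ is a linear combination of translates of $f$, and therefore
\[
|\g^{\iota g+sp^0}|\leq K^{|g|+|s|}\quad\text{for all }(g,s).
\]

The constant $K$ does not depend on $\eps$. Hence the points $z$ and $x$ associated to $\g$ in (\ref{deformed}) stay in a fixed compact subset of $\TT$, and $\g^{p^0}$ is bounded away from $0$. Choose $k$ such that all the vectors $kp^0\pm\e_j$ lie in $\mathcal C$. Then
\[
\g_j^{\pm1}=\g^{-kp^0}\,P_{kp^0\pm\e_j}\big(1,e^{-i\eps p^0};x\big)
\]
is bounded. By (\ref{deformed}), $\g_j-1$ is bounded away from $0$. So $\g$ stays in a fixed compact subset of $(\C\smallsetminus\{0,1\})^n$, and it is principal when $\eps$ is small.
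\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

It suffices to treat each residue class of $N$ modulo $4$. By Lemma~\ref{intertwiner} and (\ref{norm}), we have to estimate $\max_{g\in[0,N)^d}|F_0(g)|$, where $F$ is the state sum of $r$.

Let $\vartheta$ be regular, and let $c_\eps$ be the largest value of $V$ on the principal solutions. As $\eps\to0$, it tends to
\[
V_\vartheta=\max\{V(x):\ \Pi(x)=e^{-i\vartheta}\}\leq\sup V.
\]

\smallskip\noindent\emph{The upper bound.} By Proposition~\ref{principal}, the level of $\mathfrak a(r)$ is at most $c_\eps$. By Proposition~\ref{slow}(2),
\[
[F]_0(g_N)\leq K^{s_N}[F]_{s_N}(g_N)\leq\exp\big(\tfrac N{4\pi}(c_\eps+\eps\log K+o(1))\big).
\]
Letting $\eps\to0$, we get $\limsup\frac{4\pi}N\log[F]_0(g_N)\leq\sup V$. Regular vectors are dense, and Proposition~\ref{slow}(1) holds with one constant on all of $\Z^d$. So the same bound holds for the maximum over $[0,N)^d$.

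\smallskip\noindent\emph{The lower bound.} Suppose that $r$ is generic. The varieties $\Gamma$ and $\TT^\circ$ and the map $\Pi$ are defined over $\Q$. So the fiber of $\Pi$ through $r$ consists of $\deg\Pi$ generic points $r_i$, all in $\TT^\circ$. By Proposition~\ref{principal}, the classes $\mathfrak a(r_i)$ span a space of dimension $\deg\Pi$, in which every non-zero vector has finite level.

We filter this space by the level. On the subspace of level at most $c$, the coefficients $A_\g$ with $V(\g)=c$ are determined by the asymptotics of the integrals. They are therefore linear forms, and they vanish simultaneously exactly on the subspace of level less than $c$. So the graded piece at $c$ has dimension at most the number of principal solutions with $V(\g)=c$. There are exactly $\deg\Pi$ principal solutions, so all these inequalities are equalities. In particular, one of the classes $\mathfrak a(r_i)$ has level $c_\eps$.

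There is a field automorphism of $\C$ which fixes $\sqrt{-1}$ and sends this $r_i$ to $r$. Let it act on the coefficients of rational functions. It preserves the functions $d_l$ and the degrees, hence the heights. It sends the numbers $\chi_j$ and $\tau_j$ of $r_i$ to those of $r$, for a suitable choice of logarithms. By Lemma~\ref{class}, the class $\mathfrak a(r)$ has level $c_\eps$ for this choice.

By Proposition~\ref{morse}, $|F(p_N+\iota g)|\geq\exp(Nc_\eps/4\pi-o(N))$ for some $g$ in a fixed finite set. By Proposition~\ref{slow}(2), and since $\Delta_N(\Phi,r)$ does not depend on the logarithms,
\[
\liminf_{N\to\infty}\frac{4\pi}N\log\Delta_N(\Phi,r)\geq c_\eps-\eps\log K.
\]
Letting $\eps\to0$, we see that the left hand side is at least $V_\vartheta$ for every regular $\vartheta$.

Finally, the image under $\Pi$ of the point given by Lemma~\ref{max} has coordinates of modulus $1$. Since $\Pi$ is open and $V$ is continuous on $\Gamma$, there are regular vectors $\vartheta$ with $V_\vartheta$ arbitrarily close to $\sup V$.\qed

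\section{Behavior under the mapping class group: hyperbolic volume}
\label{surfaces}

\subsection{The volume function of a surface}

We use ideal triangulations without self-folded triangles. By \cite{FG1}, such a triangulation $\la$ gives coordinates $x\in\TT$ on the space of framed $\PGL_m(\C)$--local systems on $S$. Let $\mathcal P$ be the set of cusps of the universal cover of $S$. A point $x$ determines a representation of $\pi_1(S)$, and an equivariant map $\mathsf f_x$ from $\mathcal P$ to the complete flags in $\C^m$. For $x$ outside countably many hypersurfaces, the flags at distinct cusps are in general position.

A diagonal exchange is a composition of $c_m=\binom{m+1}3$ mutations, and $\Phi^m_{\la\la'}$ is a composition of diagonal exchanges. For four flags in general position, let $B_m(F_0,F_1,F_2,F_3)$ be the sum, over $j_0+j_1+j_2+j_3=m-2$, of the values of $D$ at the cross-ratio of the four lines that the flags induce in the plane $\C^m/(F_0^{j_0}+\cdots+F_3^{j_3})$. We use two known facts.

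\begin{enumerate}
\item The numbers $-a_j$ occurring in a diagonal exchange are these cross-ratios, for the flags at the vertices of the square \cite{FG1,DGG}. So the contribution of the exchange to $V$ is the value of $B_m$ on these flags, with a sign determined by the orientation.
\item The function $B_m$ is an alternating invariant cocycle, and $|B_m|\leq c_mv_{\mathrm{tet}}$. On the osculating flags of the Veronese curve, it is $c_m$ times the signed volume of the corresponding ideal tetrahedron \cite{BBI}.
\end{enumerate}

Let $C_*$ be the complex of real alternating chains on $\mathcal P$, modulo the action of $\pi_1(S)$. This action is free on simplices of positive dimension, so $H_k(C_*)=H_k(S,\partial S;\R)$ for $k\geq2$. Here we regard $S$ as a compact surface with boundary. A triangulation gives a $2$--cycle $[\la]$ in $C_*$. The tetrahedra of a sequence of diagonal exchanges from $\la$ to $\la'$ form a chain with boundary $[\la']-[\la]$. Since $H_3(C_*)=0$, we have
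\begin{equation}
\label{cocycle}
V(x)=\pm\langle\mathsf f_x^*B_m,\mathsf c\rangle\quad\text{for every }\mathsf c\in C_3\text{ with }\partial\mathsf c=[\la']-[\la].
\end{equation}

Since $V(\bar x)=-V(x)$, Theorem~\ref{thm1} gives $d_m(\la,\la')=\sup|V|$. So $d_m$ is a pseudo-metric on the set of triangulations, invariant under the mapping class group.

\begin{lem}
\label{filling}
Fix a singular relative fundamental cycle $\mathsf w$ of $(S,\partial S)$. There is a constant $C$ with the following property. For every orientation-preserving homeomorphism $\phi$ and every real singular relative $3$--chain $\mathsf c$ with $\partial\mathsf c=\phi\mathsf w-\mathsf w$,
\[
d_m(\la,\phi\la)\leq c_mv_{\mathrm{tet}}\|\mathsf c\|_1+C.
\]
\end{lem}

\begin{proof}
Choose an equivariant map from the universal cover of $S$ to $\mathcal P$ which sends each boundary line to its own cusp. Applied to vertices, it gives a chain map from relative singular chains to $C_*$ which does not increase the $\ell^1$--norm. The image of $\mathsf w$ differs from $[\la]$ by a boundary.

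Two choices of the map are related by the prism homotopy, which has bounded norm. Comparing our choice with its conjugate by $\phi$, we see that the image of $\phi\mathsf w$ differs from $[\phi\la]$ by the boundary of a chain whose norm is bounded independently of $\phi$. The lemma now follows from (\ref{cocycle}), the bound on $B_m$ and the continuity of $V$.
\end{proof}

\subsection{Pseudo-Anosov maps}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Compose the holonomy of the hyperbolic metric of $M_\phi$ with the irreducible representation $\PGL_2\to\PGL_m$, and frame it by the Veronese flags at the parabolic fixed points. Distinct cusps have distinct fixed points, so we obtain a point $x\in\TT^\circ$. The tetrahedra between $\la$ and $\phi^k\la$ form a fundamental cycle of the $k$--fold cyclic cover of $M_\phi$. Hence $|V(x)|=k\,c_m\vol(M_\phi)$, which gives the lower bound.

By the theorem of Gromov and Thurston \cite{Th}, $M_\phi$ has a relative fundamental cycle of norm at most $\vol(M_\phi)/v_{\mathrm{tet}}+\eps$. Lift each of its simplices once to the infinite cyclic cover $S\times\R$, and project to $S$. We get a chain $\mathsf c_0$, of no larger norm, with $\pm\partial\mathsf c_0=\phi\mathsf w-\mathsf w$ for some relative fundamental cycle $\mathsf w$ of $S$. Applying Lemma~\ref{filling} to $\pm\sum_{j=0}^{k-1}\phi^j\mathsf c_0$, we obtain
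\[
d_m(\la,\phi^k\la)\leq k\,c_m\big(\vol(M_\phi)+\eps v_{\mathrm{tet}}\big)+C,
\]
with $C$ independent of $k$. We let $k\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $r$ is fixed by $\phi$, it lies in the set $\TT^\circ$ of $\Phi^m_{\la,\phi^k\la}$ for every $k$, and $L_N^k$ is the corresponding intertwiner. The dimension of $\rho_N$ is at most $N^d$. Bounding the eigenvalues of $L_N$, we get
\[
|\operatorname{Trace}L_N|\leq N^d\,\|L_N^k\|^{1/k}\leq N^d\,\Delta_N(\Phi^m_{\la,\phi^k\la},r)^{1/k}.
\]
By the inequality in Theorem~\ref{thm1}, the upper limit in the statement is at most $d_m(\la,\phi^k\la)/k$. We conclude by Theorem~\ref{thm2}.
\end{proof}

\subsection{The Weil--Petersson metric}

We use two theorems of J.~Brock \cite{Br}. The pants graph of $S$ is equivariantly quasi-isometric to the Weil--Petersson metric. The volume of the convex core of a quasi-Fuchsian manifold is comparable, up to multiplicative and additive constants, to the Weil--Petersson distance between its two conformal boundaries.

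Pinch two pants decompositions with no common curve, one on each boundary. The volume of the convex core is continuous under this degeneration \cite{Ta}. So the convex core of the limiting maximal cusp has volume comparable to the distance between the two decompositions in the pants graph.

\begin{proof}[Proof of Theorem~\ref{thm3}]
We may assume that $S$ is not the three-punctured sphere.

Let $T$ be the Dehn twist along a curve $\g$. We first show that $d_m(\la,T^j\la)$ is bounded in $j$. Let $Y$ be the complement in $S\times[0,1]$ of a tubular neighborhood of $\g\times\{\frac12\}$, and fix a fundamental cycle of $Y$ which restricts to $\mathsf w$ at both ends. For each $j$ there is a map $Y\to S$ which is the identity on $S\times\{0\}$, is $T^j$ on $S\times\{1\}$, sends $\partial S\times[0,1]$ to $\partial S$, and sends the boundary torus into an annulus around $\g$.

The image of the torus is a $2$--cycle of bounded norm in the annulus. Since $\Z$ is amenable, it bounds a chain of bounded norm \cite{MM}. So $T^j\mathsf w-\mathsf w$ bounds a chain of bounded norm, and Lemma~\ref{filling} applies.

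The stabilizer of a pants decomposition is virtually generated by commuting twists. So $\phi\mapsto d_m(\la,\phi\la)$ is bounded on each such stabilizer. This function is subadditive, and the mapping class group has finitely many orbits of vertices and edges in the pants graph. The upper bound follows.

For the lower bound, fix a pants decomposition $\mathcal D$. Choose finitely many mapping classes $\psi_i$, more than the number of curves of $\mathcal D$, such that no two of the $\psi_i\mathcal D$ share a curve. For every $\phi$, some $\phi\psi_i\mathcal D$ has no curve in common with $\mathcal D$. At the cost of an additive constant, we may thus assume that $\mathcal D$ and $\phi\mathcal D$ have no common curve.

Let $x\in\TT^\circ$ be given by the corresponding maximal cusp, composed with the Veronese embedding. Each side of its convex core is a union of totally geodesic three-punctured spheres, each made of two ideal triangles. Enlarge $\mathcal P$ by the lifts of the curves of $\mathcal D$ and $\phi\mathcal D$, which are sent to their parabolic fixed points. We still have $H_3(C_*)=0$.

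The triangulation of the first side differs from $[\la]$ by the boundary of a fixed chain. That of the second side differs from $[\phi\la]$ by the boundary of the image of this chain under $\phi$. By (\ref{cocycle}), $|V(x)|$ is therefore $c_m$ times the volume of the convex core, up to a bounded error. The lower bound follows.
\end{proof}

\end{document}
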